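\documentclass{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\def\H{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Mob{\operatorname{Mob}}
\def\re{\operatorname{Re}}

\title[The Hubbard--Masur theorem for infinite surfaces]{The Hubbard--Masur theorem for infinite hyperbolic surfaces: bounded differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X_0$ be a complete borderless hyperbolic surface of arbitrary topological type. We prove that every bounded measured lamination on $X_0$ comes from the vertical foliation of exactly one bounded holomorphic quadratic differential, and that this correspondence is a homeomorphism for the uniform weak* topology. We deduce that the harmonic map bordification of the Teichm\"uller space $T(X_0)$ coincides with Thurston's bordification $T(X_0)\cup PML_{bdd}(X_0)$, which is therefore a closed ball in a Banach space.
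\end{abstract}

\maketitle

\section{Introduction}

Let $X_0$ be a complete hyperbolic surface without border, of any topological type. Two spaces describe the ways of leaving $X_0$ inside its Teichm\"uller space $T(X_0)$. One is the Banach space $Q_{bdd}(X_0)$ of holomorphic quadratic differentials that are bounded in the hyperbolic metric. The other is the cone $ML_{bdd}(X_0)$ of bounded measured laminations.

On a closed surface these are the same space. Hubbard and Masur \cite{HM} proved that every measured foliation is the vertical foliation of a unique holomorphic quadratic differential (cf.\ also Kerckhoff \cite{Ke} and Wolf \cite{Wo2}). Wolf \cite{Wo1} parametrized Teichm\"uller space by the Hopf differentials of harmonic maps. He showed that the radial compactification of this parametrization is Thurston's compactification, which is a closed ball \cite{Th}.

The ingredients of both theorems are available on infinite surfaces. The harmonic map parametrization of $T(X_0)$ by $Q_{bdd}(X_0)$ is due to Wan \cite{Wa}, Li and Tam \cite{LT}, Tam and Wan \cite{TW} and Markovi\'c \cite{Ma}. Extending Bonahon's work \cite{Bo}, \v Sari\'c \cite{Sa1} embedded $T(X_0)$ into the space of projective geodesic currents with the uniform weak* topology, and identified its boundary with $PML_{bdd}(X_0)$ (cf.\ also \cite{MS}, \cite{BS}). We settle the problem of whether the theorems of Hubbard--Masur and Wolf hold in this setting. To our knowledge, both were open even for the hyperbolic plane $\H$.

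The closest earlier results concern \emph{integrable} differentials. Strebel \cite{St2} proved that an integrable differential on the disk is determined by its heights. \v Sari\'c \cite{Sa2} extended this to all hyperbolic Riemann surfaces, and gave a sufficient condition for a non-integrable differential to define a bounded lamination. In \cite{Sa3} he studied the realization of foliations with finite Dirichlet integral. Gupta and Wolf \cite{GW} treated differentials with poles of higher order on closed surfaces. A bounded differential usually has infinite area, and its lamination can be nontrivial near every point of $\H$. Lifts from closed surfaces are examples. The Dirichlet principle then cannot be applied globally.

\vskip .2 cm

Given $\varphi\in Q_{bdd}(X_0)$, lift it to $\H$ and replace each vertical trajectory by the geodesic with the same endpoints. We show in \S 4 that this defines a bounded measured lamination $\mu_\varphi$. We write $\|\varphi\|$ for the hyperbolic supremum norm of $\varphi$, and $\|\mu\|$ for the supremum of the masses that $\mu$ gives to boxes of geodesics of Liouville measure $\log 2$.

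\vskip .2 cm

\noindent {\bf Theorem 1.} {\it Let $X_0$ be a complete borderless hyperbolic surface. The map
$$
Q_{bdd}(X_0)\to ML_{bdd}(X_0),\qquad \varphi\mapsto\mu_\varphi,
$$
is a homeomorphism from the norm topology onto the uniform weak* topology. There is a constant $C$, independent of $X_0$, such that}
$$
C^{-1}\|\varphi\|^{1/2}\leq\|\mu_\varphi\|\leq C\|\varphi\|^{1/2}.
$$

\vskip .2 cm

\noindent {\bf Remark.} For closed surfaces this is the Hubbard--Masur theorem together with an estimate that does not depend on the genus. The lower bound comes from a compactness argument and is not effective. Some growth condition on $\varphi$ is needed. The vertical trajectories of $-dz^2$ on the upper half-plane are horocycles, and they disappear when straightened.

\vskip .2 cm

For $\Phi\in Q_{bdd}(X_0)$, let $h_\Phi\in T(X_0)$ be the boundary map of the harmonic diffeomorphism of $\H$ with Hopf differential $\Phi$. Let $L$ be the Liouville measure.

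\vskip .2 cm

\noindent {\bf Theorem 2.} {\it If $t_n\to\infty$ and $\Phi_n/t_n\to\varphi$ in $Q_{bdd}(X_0)$, then
$$
\frac{1}{2\sqrt{t_n}}\,h_{\Phi_n}^*L\to\mu_\varphi
$$
in the uniform weak* topology.}

\vskip .2 cm

Theorems 1 and 2 identify the two bordifications.

\vskip .2 cm

\noindent {\bf Theorem 3.} {\it The map that sends $\varphi$ to $h_{\varphi/(1-\|\varphi\|)}$ when $\|\varphi\|<1$, and to $[\mu_\varphi]$ when $\|\varphi\|=1$, is a homeomorphism from the closed unit ball of $Q_{bdd}(X_0)$ onto Thurston's bordification $T(X_0)\cup PML_{bdd}(X_0)$.}

\vskip .2 cm

Our method comes from the proof in \cite{Sa1} that earthquake paths converge. If a uniform statement fails, one moves the places where it fails to the origin by isometries and passes to a weak* limit. This needs a weak* convergence lemma in which all the data are allowed to vary, and we prove one for quadratic differentials in \S 5. We use the method for uniqueness as well as for convergence. Two differentials with the same lamination define two harmonic maps into one tree. As in \cite{Wo2}, their distance is subharmonic. We recenter where this distance is almost maximal, a device familiar from the work on the Schoen conjecture \cite{Ma}, \cite{BH}, and find a lamination with an atom of infinite mass.

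\section{Quadratic differentials and their leaves}

We use the disk model of $\H$, with metric $\rho|dz|$, distance $d_\H$, boundary $S^1$ and M\"obius group $\Mob$. The harmonic measure of an arc $J\subset S^1$ at $z$ is $\omega(z,J)$. The letter $C$ stands for positive universal constants.

The space $Q_{bdd}(\H)$ consists of the holomorphic quadratic differentials with $\|\varphi\|=\sup|\varphi|/\rho^2<\infty$. The norm is $\Mob$-invariant, and a bounded sequence has a locally uniformly convergent subsequence. If $X_0=\H/\Gamma$, then $Q_{bdd}(X_0)$ is the subspace of $\Gamma$-invariant elements.

Let $\varphi\neq 0$. Away from its zeros, $\varphi=d\zeta^2$ in a natural coordinate $\zeta=x+iy$, and the vertical trajectories are the curves $x=const$. A \emph{leaf} is a vertical trajectory that does not run into a zero. Only countably many trajectories are excluded. A leaf is a properly embedded line (cf.\ \cite[\S\S 14--15]{St}), and the two components of its complement are its \emph{sides}.

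A \emph{transversal} is a compact $C^1$ arc that avoids the zeros and is transverse to the trajectories. It meets each leaf at most once, by the Poincar\'e--Hopf formula, because zeros have negative index. Countably many transversals meet all the leaves, and $|\re\sqrt\varphi|=|dx|$ defines a measure $m_\varphi$ without atoms on the set of leaves. Put
$$
d_\varphi(z,w)=m_\varphi\{\text{leaves separating $z$ from $w$}\},
$$
and $d_0=0$. This is a pseudo-metric, and every piecewise smooth path $\sigma$ from $z$ to $w$ satisfies
\begin{equation}\label{eq:lip}
d_\varphi(z,w)\leq\int_\sigma|\re\sqrt\varphi|,
\end{equation}
with equality when $\sigma$ is a transversal. Hence $d_\varphi\leq\|\varphi\|^{1/2}d_\H$.

The sides of the leaves crossing a transversal are nested. Therefore, in a coordinate rectangle, $d_\varphi(\cdot,p)$ has the form $|x-x_0|+const$. It follows that $d_\varphi(\cdot,p)$ is subharmonic, the zeros of $\varphi$ being removable. For a side $S$ of a leaf $\ell$, we define the \emph{depth function} $v_S$ to be $d_\varphi(\cdot,\ell)$ on $S$ and $0$ elsewhere. It is subharmonic, $\|\varphi\|^{1/2}$-Lipschitz and constant on leaves.

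Any two points $p,p'$ that are not zeros are joined by a finite chain $\sigma$ of transversals. Let $\kappa(\ell,S)$ be a bounded Borel function of a leaf and one of its sides, which changes sign when the side is changed. Successive crossings of a leaf by $\sigma$ have opposite directions, so
\begin{equation}\label{eq:cross}
\int_\sigma\kappa(\ell,S)\,|\re\sqrt\varphi|=\int\kappa(\ell,S')\,dm_\varphi(\ell).
\end{equation}
On the left, $\ell$ is the leaf being crossed and $S$ is the side being entered. On the right, $\ell$ runs over the leaves that separate $p$ from $p'$, and $S'$ is the side containing $p'$.

\begin{lemma}\label{lem:path}
Let $f$ be continuous on $\H$ and equal to a $1$-Lipschitz function of $x$ in each small coordinate rectangle. Then $|f(p')-f(p)|\leq d_\varphi(p,p')$.
\end{lemma}

\begin{proof}
For almost every leaf $\ell$, the transverse derivative of $f$ towards a side $S$ exists and is the same at all points of $\ell$. Use it as $\kappa(\ell,S)$ in \eqref{eq:cross}. The case where $p$ or $p'$ is a zero follows by continuity.
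\end{proof}

\section{Geodesic currents and the uniform weak* topology}

We recall the setting of \cite{Sa1}. Let $G(\H)=S^1\times S^1-diag$ be the space of oriented geodesics. A \emph{box} is a product $Q=[a,b]\times[c,d]$ of disjoint closed arcs, and $Q^\perp=[b,c]\times[d,a]$. The Liouville measure is $L=|d\xi||d\eta|/|\xi-\eta|^2$. It satisfies
\begin{equation}\label{eq:bon}
e^{-L(Q)}+e^{-L(Q^\perp)}=1 .
\end{equation}
When $L$ is regarded as a measure on unoriented geodesics, those crossing a segment have measure equal to its length.

A \emph{geodesic current} is a Radon measure $\alpha$ on $G(\H)$ that is invariant under reversal of orientation. It is \emph{bounded} if $\|\alpha\|=\sup_{L(Q)=\log2}\alpha(Q)$ is finite. A \emph{measured lamination} is a current whose support contains no pair of crossing geodesics. The cone $ML_{bdd}(X_0)$ consists of the bounded $\Gamma$-invariant measured laminations. A weak* limit of measured laminations is a measured lamination.

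Let $K_t(z)$ be the compact set of geodesics both of whose complementary arcs have harmonic measure at least $t$ at $z$. Every box with $L(Q)=\log 2$ lies in some $K_{1/4}(z)$. Conversely, $\alpha(K_t(z))\leq C(t)\|\alpha\|$, with $C(t)$ independent of $z$.

The \emph{uniform weak* topology} on bounded currents is defined by the seminorms
$$
\|\alpha\|_f=\sup_{\gamma\in\Mob}\Big|\int f\,d(\gamma^*\alpha)\Big|,\qquad f\in C_c(G(\H)).
$$
Thus $\alpha_n-\beta_n\to0$ in this topology if and only if $\gamma_n^*(\alpha_n-\beta_n)\to0$ in the weak* topology for every sequence $\gamma_n\in\Mob$. We refer to pulling back by such a sequence as \emph{recentering}.

Fix $f_0\geq0$ equal to $1$ on a box of Liouville measure $\log 2$, and put $N(\alpha)=\|\alpha\|_{f_0}$. Then $N$ is continuous and comparable to $\|\cdot\|$. On a set where $N$ is bounded, countably many seminorms define the topology, so it is enough to work with sequences. The space of projective currents is identified with $\{N=1\}$. Hence $[\alpha_n]\to[\alpha]$ if and only if $c_n\alpha_n\to\alpha$ for some $c_n>0$.

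The space $T(X_0)$ consists of the normalized quasisymmetric maps $h$ of $S^1$ that conjugate $\Gamma$ into $\Mob$. By \cite[Theorem 1]{Sa1}, the map $h\mapsto[h^*L]$ is a homeomorphism of $T(X_0)$ onto its image, and the boundary of the image is $PML_{bdd}(X_0)$. Their union is \emph{Thurston's bordification}.

\section{Straightening the leaves}

Throughout this section $\varphi\in Q_{bdd}(\H)$ is nonzero. We use two Phragm\'en--Lindel\"of estimates, Lemma \ref{lem:PL} and Corollary \ref{cor:PL}, which are proved in the Appendix. A leaf is \emph{good} if its two ends converge to two distinct points of $S^1$.

\begin{lemma}\label{lem:land}
All but countably many leaves are good.
\end{lemma}

\begin{proof}
Suppose that an end of a leaf $\ell$ does not converge. Then there is a sector $\Sigma=\{\theta_1<\arg z<\theta_2\}$ which is crossed, from one radius to the other, by subarcs $\sigma_n\subset\ell$ tending to $S^1$.

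The subharmonic function $v=d_\varphi(\cdot,\ell)$ vanishes on $\sigma_n$ and grows at most like $\log\frac1{1-|z|}$. So its values on the two radii are integrable against harmonic measure in $\Sigma$. Let $u$ be the Poisson integral in $\Sigma$ of these values, with zero data on the circular arc. The maximum principle gives $v\leq u$ in the part of $\Sigma$ between $0$ and $\sigma_n$, and hence in all of $\Sigma$. Thus $d_\varphi(\cdot,\ell)$ tends to $0$ on an open arc of $S^1$.

Two leaves that meet the same transversal are at positive $d_\varphi$-distance, so they give disjoint open arcs. Therefore only countably many leaves have an end that does not converge.

If both ends of a leaf converge to the same point, then one of its sides $S$ accumulates on $S^1$ only at that point. Corollary \ref{cor:PL} gives $v_S=0$, which is false.
\end{proof}

Each side $S$ of a good leaf has a closed arc $J(S)=\overline S\cap S^1$. Along a transversal these arcs are nested, so their endpoints vary monotonically. We define $\mu_\varphi$ as the image of $m_\varphi$ under the map taking a good leaf to the geodesic with the same endpoints, counted with both orientations. We put $\mu_0=0$.

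Disjoint leaves give geodesics that do not cross. Moreover $\mu_\varphi\neq0$, $\mu_{t\varphi}=\sqrt t\,\mu_\varphi$ for $t>0$, and $\mu_{\gamma^*\varphi}=\gamma^*\mu_\varphi$ for $\gamma\in\Mob$.

The next definition lets us treat leaves together with the preimages of geodesics under harmonic maps.

\begin{definition}
A \emph{system of walls} is a measure space of properly embedded lines in $\H$, each with two distinct endpoints on $S^1$, such that the lines through any given point form a null set. Let $d(z,w)$ be the measure of the walls separating $z$ from $w$. Let $\alpha$ be the measure on $G(\H)$ obtained by straightening the walls. The system has \emph{constants} $(A,B)$ if $d\leq A\,d_\H$ and if, for all $z\in\H$ and $0<t\leq1/4$, the walls having a side $S$ with
\begin{equation}\label{eq:mis}
z\in S\quad\text{and}\quad\omega(z,J(S))\leq t
\end{equation}
have measure at most $At+B$.
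\end{definition}

A wall satisfying \eqref{eq:mis} passes over $z$ when it is straightened.

\begin{lemma}\label{lem:walls}
The good leaves of $\varphi$ form a system of walls with constants $(C_0\|\varphi\|^{1/2},0)$, where $C_0$ is the constant of Lemma \ref{lem:PL}.
\end{lemma}

\begin{proof}
Two sides satisfying \eqref{eq:mis} both contain $z$. They cannot cover $\H$, since their arcs do not cover $S^1$. As their leaves are disjoint, they are nested. So these sides form a chain.

If $S$ is in the chain, then the leaves of the smaller members separate $z$ from the leaf of $S$. By Lemma \ref{lem:PL} they have measure at most $v_S(z)\leq C_0\|\varphi\|^{1/2}t$. A countable increasing sequence is cofinal in the chain, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:bdd}
A system of walls with constants $(A,B)$ satisfies $\|\alpha\|\leq C(A+B)$. In particular $\mu_\varphi\in ML_{bdd}(\H)$ and $\|\mu_\varphi\|\leq C\|\varphi\|^{1/2}$.
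\end{lemma}

\begin{proof}
Let $Q=[a,b]\times[c,d]$ have Liouville measure $\log2$. Choose $z,z'$ with $\omega(z,[b,c])\geq3/4$, $\omega(z',[d,a])\geq3/4$ and $d_\H(z,z')\leq C$. A wall with one endpoint in $[a,b]$ and the other in $[c,d]$ separates $z$ from $z'$, unless it satisfies \eqref{eq:mis} with $t=1/4$ at one of these points. Hence $\alpha(Q)\leq CA+2(A/4+B)$.
\end{proof}

\section{The fundamental lemma}

We show that locally uniform convergence of uniformly bounded differentials implies weak* convergence of their laminations. We first reduce this to a statement about distances.

\begin{lemma}\label{lem:four}
Consider systems of walls with constants $(A,B_n)$, where $B_n\to0$, and a system with constants $(A,0)$. If $d_n\to d$ pointwise, then $\alpha_n\to\alpha$ in the weak* topology.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bdd} we may assume that $\alpha_n\to\alpha'$, and we must show that $\alpha'=\alpha$. For all but countably many $\xi\in S^1$, the geodesics ending at $\xi$ form a null set for $\alpha+\alpha'$. It suffices to compare the two measures on a box $Q=[a,b]\times[c,d]$ whose four corners are such points.

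Choose disjoint closed arcs $N'_\xi$ around the corners $\xi$, each meeting only one of $[a,b]$ and $[c,d]$. Choose closed arcs $N_\xi$ around $\xi$ in the interior of $N'_\xi$. Let $E$ be the compact set of geodesics that, for some $\xi$, have one endpoint in $N_\xi$ and the other outside the interior of $N_\xi'$. Given $\epsilon>0$, take the $N_\xi$ so short that $(\alpha+\alpha')(E)<\epsilon$. Given $t\leq1/4$, choose points $z_\xi$ with $\omega(z_\xi,N_\xi)\geq1-t$, and put
$$
P_n=\tfrac12\big[d_n(z_a,z_c)+d_n(z_b,z_d)-d_n(z_b,z_c)-d_n(z_d,z_a)\big].
$$
A wall contributes $1$ to $P_n$ if it separates $\{z_b,z_c\}$ from $\{z_d,z_a\}$. It contributes $-1$ if it separates $\{z_a,z_c\}$ from $\{z_b,z_d\}$, and $0$ otherwise.

Discard the walls whose geodesics are in $E$ and those that satisfy \eqref{eq:mis} at some $z_\xi$. Consider a remaining wall. If it has no endpoint in any $N_\xi$, then each $z_\xi$ lies in the side whose arc contains $\xi$. It then contributes $1$ if it joins $[a,b]$ to $[c,d]$, and $0$ otherwise. If it has an endpoint in $N_\xi$, then both endpoints are in $N'_\xi$. It then does not join $[a,b]$ to $[c,d]$, and it contributes $0$ because the other three points lie in one side. Therefore
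$$
|P_n-\alpha_n(Q)|\leq2\alpha_n(E)+8(At+B_n).
$$
The same estimate holds for the limit system. Letting $n\to\infty$ gives $|\alpha'(Q)-\alpha(Q)|\leq2\epsilon+16At$, and $\epsilon$ and $t$ are arbitrary.
\end{proof}

\begin{lemma}\label{lem:fund}
Let $\varphi_n\to\varphi$ locally uniformly, with $\sup\|\varphi_n\|<\infty$. Then $d_{\varphi_n}\to d_\varphi$ locally uniformly, and $\mu_{\varphi_n}\to\mu_\varphi$ in the weak* topology.

Suppose moreover that $\varphi\neq0$, and let $\tau$ be a transversal for $\varphi$. For all but countably many $z_0\in\tau$, the arcs and the depth functions of the $\varphi_n$-leaf through $z_0$ converge to those of the $\varphi$-leaf through $z_0$.
\end{lemma}

\begin{proof}
The convergence of the laminations follows from that of the distances, by Lemmas \ref{lem:walls} and \ref{lem:four}. If $\varphi=0$, then $d_{\varphi_n}\to0$ by \eqref{eq:lip}. So assume that $\varphi\neq0$, and scale so that $\|\varphi_n\|\leq1$.

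Parametrize $\tau$ by its transverse measure $x$. For large $n$ it is also a transversal for $\varphi_n$. Let $\ell(x)$ and $\ell_n(x)$ be the trajectories through $\tau(x)$. Their sides are $S^\pm(x)$ and $S_n^\pm(x)$, where $+$ is the direction of increasing $x$. Call an interior parameter $x$ \emph{generic} if $\ell(x)$ and all these $\ell_n(x)$ are good leaves, and if the endpoints of the good leaves $\ell(x')$ converge to those of $\ell(x)$ as $x'\to x$. By Lemma \ref{lem:land} and monotonicity, all but countably many parameters are generic.

\vskip .2 cm

\noindent {\bf Step 1.} Fix a generic $x$. Let $J^\pm$ be the arcs of $\ell(x)$, with common endpoints $\xi,\eta$. Let $J_n^\pm$ and $v_n^\pm$ be the arcs and depth functions of $\ell_n(x)$. We claim that $J_n^\pm\to J^\pm$, and that $v_n^\mp\to0$ on $S^\pm(x)$.

Pass to a subsequence along which $J_n^\pm\to I^\pm$ and $v_n^\pm\to v^\pm$. The sets $I^\pm$ are closed arcs, possibly a point and the whole circle, and they have at most two common points. The functions $v^\pm$ are subharmonic and $1$-Lipschitz. They are constant on the leaves of $\varphi$, because the natural coordinates converge. By Lemma \ref{lem:PL}, $v^\pm$ tends to $0$ at every point of $S^1-I^\pm$.

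For $x'>x$ we have $v^+=x'-x>0$ on $\ell(x')$. If this leaf is good, its endpoints must therefore lie in $I^+$. Letting $x'\to x$ shows that $\xi,\eta\in I^+$. Likewise $\xi,\eta\in I^-$. Hence $\{I^+,I^-\}=\{J^+,J^-\}$.

Suppose that $I^+=J^-$. The function equal to $v^+$ on $S^+(x)$ and to $0$ elsewhere is subharmonic and Lipschitz, since $v^+=0$ on $\ell(x)$. It tends to $0$ on $S^1-\{\xi,\eta\}$, so it vanishes by Corollary \ref{cor:PL}. This contradicts $v^+>0$ on $\ell(x')$. Thus $I^\pm=J^\pm$. The same use of Corollary \ref{cor:PL} now shows that $v^\mp=0$ on $S^\pm(x)$.

\vskip .2 cm

\noindent {\bf Step 2.} Fix $p\in\H$. We claim that, for almost every $x$, the point $p$ lies on corresponding sides of $\ell(x)$ and $\ell_n(x)$ for all large $n$.

There is a threshold $x_0$ such that $p\in S^+(x)$ for $x<x_0$ and $p\in S^-(x)$ for $x>x_0$. Take generic parameters $x<x'<x_0$. If $p\notin S_n^+(x)$, then the $\varphi_n$-leaves through $\tau((x,x'))$ separate $p$ from $\ell_n(x')$. The depth of $p$ in $S_n^-(x')$ is then at least $x'-x-o(1)$. By Step 1 at $x'$, this happens for only finitely many $n$. The case $x>x_0$ is symmetric.

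\vskip .2 cm

\noindent {\bf Step 3.} Let $p,p'$ be points that are not zeros of $\varphi$, and join them by a chain $\sigma$ of transversals. Put $\kappa(\ell,S)=1_S(p')-1_S(p)$. For both $\varphi$ and $\varphi_n$, the right side of \eqref{eq:cross} is the distance from $p$ to $p'$. By Step 2, the integrands on the left converge almost everywhere on $\sigma$. Dominated convergence gives $d_{\varphi_n}(p,p')\to d_\varphi(p,p')$. The convergence is locally uniform because the distances are uniformly Lipschitz.

Finally, for generic $x$ we have $v_n^++v_n^-=d_{\varphi_n}(\cdot,\tau(x))\to d_\varphi(\cdot,\tau(x))$. With Step 1, this shows that $v_n^\pm$ converge to the depth functions of $\ell(x)$.
\end{proof}

\begin{corollary}\label{cor:norm}
Every $\varphi\in Q_{bdd}(\H)$ satisfies $\|\varphi\|^{1/2}\leq C\|\mu_\varphi\|$.
\end{corollary}

\begin{proof}
Otherwise there are $\varphi_n$ with $\|\varphi_n\|=1$ and $\|\mu_{\varphi_n}\|\to0$. Recenter so that $|\varphi_n(0)|\geq\rho(0)^2/2$. A subsequence converges to some $\varphi\neq0$, and Lemma \ref{lem:fund} gives $\mu_\varphi=0$. This is impossible.
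\end{proof}

\section{Uniqueness of the differential}

\begin{theorem}\label{thm:inj}
If $\varphi_1,\varphi_2\in Q_{bdd}(\H)$ and $\mu_{\varphi_1}=\mu_{\varphi_2}$, then $\varphi_1=\varphi_2$.
\end{theorem}

\begin{proof}
Write $\mu$ for the common lamination. If $\mu=0$, then both differentials vanish. So assume that both are nonzero and have norm at most $1$.

\vskip .2 cm

\noindent {\bf Step 1: matching the leaves.} Call two good leaves of one differential \emph{parallel} if they have the same endpoints. Every good leaf in the strip between two parallel leaves is parallel to them, and these leaves have positive measure. So a geodesic that is not an atom of $\mu$ comes from at most one leaf.

If a geodesic is an atom of mass $a$, orient it, and number each of its leaves by the measure of the parallel leaves on its left. This identifies those leaves with $[0,a]$, up to null sets.

Matching geodesics and numbers gives a measure-preserving bijection between almost all leaves of $\varphi_1$ and almost all leaves of $\varphi_2$. We call matched leaves \emph{partners}, and we match their sides by their arcs. Inclusions between sides are determined by the arcs and the numbers, so the matching preserves them.

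Take two copies of $\H$, and write $z^1,z^2$ for the copies of a point $z$. A pair of partners divides the union of the two copies into two parts, by using the $\varphi_i$-leaf in the $i$-th copy. Let $D$ be the measure of the pairs that separate two given points. Its restriction to the $i$-th copy is $d_{\varphi_i}$.

Put $\delta(z)=D(z^1,z^2)$. Suppose that a pair separates $z^1$ from $z^2$ and that its geodesic is not in $K_t(z)$, where $t\leq1/4$. Then one of the two partners satisfies \eqref{eq:mis}. Lemma \ref{lem:walls} gives
\begin{equation}\label{eq:delta}
\delta(z)\leq2C_0t+\mu(K_t(z)).
\end{equation}
In particular $D$ is finite and $\delta$ is bounded. Also, $\delta$ is $2$-Lipschitz.

Any two of the divisions are nested. Hence $D$ satisfies the four point condition, and its metric quotient embeds in an $\R$-tree. Near a point that is not a zero of $\varphi_1\varphi_2$, the image of $z^i$ lies on a segment of the tree, parametrized isometrically by the harmonic function $x_i=\re\zeta_i$. The distance between points of two segments in a tree is a convex function of $(x_1,x_2)$. So $\delta$ is subharmonic.

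If $\delta=0$, then $d_{\varphi_1}=d_{\varphi_2}$. This gives $|\re\sqrt{\varphi_1}|=|\re\sqrt{\varphi_2}|$, and so $\varphi_1=\varphi_2$. Assume from now on that $c=\sup\delta>0$.

\vskip .2 cm

\noindent {\bf Step 2: recentering.} Choose $\gamma_n\in\Mob$ with $\delta(\gamma_n(0))\to c$. Let $\varphi_{i,n}$, $\mu_n$ and $\delta_n$ be the pull-backs of $\varphi_i$, $\mu$ and $\delta$. Along a subsequence, $\varphi_{1,n}\to\psi\in Q_{bdd}(\H)$ and $\delta_n$ converges locally uniformly. The limit of $\delta_n$ is subharmonic and attains its maximum $c$ at $0$. Hence $\delta_n\to c$ everywhere.

By Lemma \ref{lem:fund}, $\mu_n\to\mu_\psi$. If $\psi=0$, then \eqref{eq:delta} gives $c\leq2C_0t$ for every small $t$. Therefore $\psi\neq0$.

Fix countably many transversals that meet all leaves of $\psi$. Almost every leaf $\ell$ of $\psi$ meets one of them at a point $z_0$ with two properties: the last assertion of Lemma \ref{lem:fund} holds at $z_0$, and the $\varphi_{1,n}$-leaf $\ell_n$ through $z_0$ has a partner $\ell_n'$ for all large $n$. Call such a leaf \emph{admissible}.

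For an admissible $\ell$, let $S^\pm$, $J^\pm$ and $v^\pm$ be its sides, arcs and depth functions. Let $v_n^\pm$ and $w_n^\pm$ be the corresponding depth functions of $\ell_n$ and $\ell'_n$. The partners define one point of the tree. Its distances to $z^1$ and $z^2$ are $(v_n^++v_n^-)(z)$ and $(w_n^++w_n^-)(z)$. In particular $w_n^+(z_0)+w_n^-(z_0)=\delta_n(z_0)\to c$.

Pass to a subsequence along which $w_n^\pm\to w^\pm$. Exactly one of the numbers $w^\pm(z_0)$ is positive, and we call the corresponding side of $\ell$ \emph{forward}.

\vskip .2 cm

\noindent {\bf Step 3: an infinite atom.} Suppose that $S^+$ is forward. We claim that there is an admissible leaf $\ell^*\subset S^-$, parallel to $\ell$, such that $d_\psi(\ell,\ell^*)>c/2$ and the side of $\ell^*$ containing $\ell$ is forward.

If $w_n^+(z)>0$, then
$$
|\delta_n(z)-v_n^-(z)-w_n^+(z)|\leq v_n^+(z).
$$
Indeed, when $z$ is on the negative side of $\ell_n$, the partners separate $z^1$ from $z^2$ and the left side is zero. Otherwise this is the triangle inequality. In the limit we obtain
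\begin{equation}\label{eq:sum}
w^+(z)\in\{0,\ c-v^-(z)\}\qquad\text{for }z\in\ell\cup S^-.
\end{equation}
The leaves $\ell_n'$ and $\ell_n$ have the same arcs, and these converge to $J^\pm$. By Lemma \ref{lem:PL}, $w^+$ tends to $0$ at every point of $S^1-J^+$.

We have $w^+(z_0)=c$. Follow a path in $S^-$ from $z_0$ towards an interior point of $J^-$, and stop at the first point $z_1$ where $w^+=c/4$. By \eqref{eq:sum}, $v^-(z_1)=3c/4$. So the leaves separating $z_0$ from $z_1$ have measure $3c/4$. Choose an admissible one, $\ell^*$, with $d_\psi(\ell,\ell^*)>c/2$.

The leaf $\ell^*$ meets the path, on which $w^+>0$. It is connected and $v^-$ is constant on it. By \eqref{eq:sum}, $w^+$ is a positive constant on $\ell^*$. Therefore the endpoints of $\ell^*$ lie in $J^+$. They also lie in $J^-$, so $\ell^*$ is parallel to $\ell$.

Let $z^*\in\ell^*$ be the point given by admissibility, and let $\ell_n^*$ be the $\varphi_{1,n}$-leaf through $z^*$. For large $n$, the leaf $\ell_n^*$ lies on the negative side of $\ell_n$. The matching preserves inclusions. So the positive side of $\ell_n'$ is contained in the side of the partner of $\ell_n^*$ that contains $\ell_n'$. The depth of $z^*$ in this larger side is at least $w_n^+(z^*)$, which has a positive limit. This proves the claim.

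Apply the claim $k$ times, passing to a further subsequence each time. We obtain successive parallel leaves of $\psi$, each at distance more than $c/2$ from the previous one. Hence the geodesic of $\ell$ has $\mu_\psi$-mass at least $kc/2$. For large $k$ this contradicts Lemma \ref{lem:bdd}.
\end{proof}

\section{Realization of bounded measured laminations}

We use the following form of the Jenkins--Strebel theorem \cite[Theorem 21.1]{St}. On a finitely punctured sphere, take disjoint, essential, non-peripheral, pairwise non-homotopic simple closed curves with positive weights. There is a unique holomorphic quadratic differential, with at most simple poles at the punctures, whose regular vertical trajectories sweep out cylinders homotopic to these curves, with transverse measures equal to the weights.

\begin{theorem}\label{thm:surj}
Every $\mu\in ML_{bdd}(\H)$ equals $\mu_\varphi$ for some $\varphi\in Q_{bdd}(\H)$.
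\end{theorem}

\begin{proof}
For $n\geq4$, divide $S^1$ into equal half-open arcs $I_1,\dots,I_n$. For each unordered pair of distinct non-adjacent arcs with $\mu(I_i\times I_j)>0$, take a cross-cut from $I_i$ to $I_j$ with this weight. Since $\mu$ is a lamination, the cross-cuts can be chosen disjoint. Their doubles across $S^1$ form a curve system as above on the sphere punctured at the $n$ division points. Let $\varphi_n$ be the resulting differential, restricted to $\H$, with $\varphi_n=0$ if there are no curves. Its poles are simple, so $\varphi_n\in Q_{bdd}(\H)$.

By uniqueness, the differential is symmetric under reflection in $S^1$. The reflection fixes the punctures, so it preserves each cylinder and each of its two ends. It therefore preserves each closed trajectory, which then meets $S^1$ exactly twice. The way the trajectory separates the punctures shows that it does so in the prescribed arcs. Hence $\mu_n=\mu_{\varphi_n}$ satisfies
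$$
\mu_n(I_i\times I_j)=\mu(I_i\times I_j)
$$
for distinct non-adjacent arcs, and it gives no mass to the other products. It follows that $\mu_n\to\mu$ in the weak* topology.

We show that $\|\mu_n\|\leq C\|\mu\|$ by bounding $\mu_n(K_{1/4}(z))$. There is a universal $C_1$ such that, if $1-|z|\geq C_1/n$, then $\omega(z,I_i)\leq1/16$ for all $i$. In this case every product $I_i\times I_j$ that meets $K_{1/4}(z)$ and has positive mass lies in $K_{1/8}(z)$. Thus
$$
\mu_n(K_{1/4}(z))\leq\mu(K_{1/8}(z))\leq C\|\mu\|.
$$
If $1-|z|<C_1/n$, then a universally bounded number of consecutive arcs carry more than $3/4$ of the harmonic measure at $z$. Every geodesic of $K_{1/4}(z)$ has an endpoint in one of them. The $\mu_n$-mass of the geodesics starting in $I_i$ equals
$$
\mu\big(I_i\times(S^1-(I_{i-1}\cup I_i\cup I_{i+1}))\big).
$$
This product has Liouville measure at most $\log2$, so its mass is at most $\|\mu\|$. The bound follows in this case too.

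By Corollary \ref{cor:norm}, the norms $\|\varphi_n\|$ are bounded. A subsequence converges locally uniformly to some $\varphi\in Q_{bdd}(\H)$, and $\mu_\varphi=\mu$ by Lemma \ref{lem:fund}.
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Theorems \ref{thm:inj} and \ref{thm:surj}, the map is a bijection for $\H$. It commutes with $\Mob$, so $\varphi$ is $\Gamma$-invariant if and only if $\mu_\varphi$ is. Thus it is a bijection for $X_0$. The inequalities are Lemma \ref{lem:bdd} and Corollary \ref{cor:norm}.

Suppose that $\|\varphi_n-\varphi\|\to0$, and let $\gamma_n\in\Mob$. Every subsequence has a further subsequence along which $\gamma_n^*\varphi_n$ and $\gamma_n^*\varphi$ converge to a common limit. Lemma \ref{lem:fund} gives $\gamma_n^*(\mu_{\varphi_n}-\mu_\varphi)\to0$ in the weak* topology. Hence $\mu_{\varphi_n}\to\mu_\varphi$ in the uniform weak* topology.

Conversely, suppose that $\mu_{\varphi_n}\to\mu_\varphi$ in the uniform weak* topology. Then $\|\mu_{\varphi_n}\|$ is bounded, and so is $\|\varphi_n\|$. If $\|\varphi_n-\varphi\|$ does not tend to $0$, we can recenter a subsequence so that $\gamma_n^*\varphi_n$ and $\gamma_n^*\varphi$ have different limits. By Lemma \ref{lem:fund} these limits have the same lamination. This contradicts Theorem \ref{thm:inj}.
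\end{proof}

\section{Convergence of harmonic maps in Thurston's closure}

We recall the facts that we need. For each $\Phi\in Q_{bdd}(\H)$ there is a quasiconformal harmonic diffeomorphism $w_\Phi$ of $\H$ with Hopf differential $\Phi$, unique up to post-composition with an isometry \cite{Wa}. Let $h_\Phi$ be its normalized boundary map. The map $\Phi\mapsto h_\Phi$ is injective \cite{LT}, a homeomorphism onto an open subset of $T(\H)$ \cite{TW}, and surjective \cite{Ma}. It commutes with $\Mob$, so it restricts to a homeomorphism $Q_{bdd}(X_0)\to T(X_0)$.

The pull-back metric is $g=\Phi+(e_++e_-)\rho^2|dz|^2+\overline\Phi$, where $e_+>e_-\geq0$ are the holomorphic and anti-holomorphic energy densities. They satisfy (cf.\ \cite{Wa})
\begin{equation}\label{eq:wan}
e_+e_-=|\Phi|^2/\rho^4,\qquad \Delta\log e_+=2(e_+-e_-)-2,\qquad 1\leq e_+\leq1+\|\Phi\|,
\end{equation}
where $\Delta$ is the hyperbolic Laplacian. Hence $w_\Phi$ is $2(1+\|\Phi\|)^{1/2}$-Lipschitz, and
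\begin{equation}\label{eq:metric}
g=4(\re\sqrt\Phi)^2+(\sqrt{e_+}-\sqrt{e_-})^2\rho^2|dz|^2 .
\end{equation}

The preimages of geodesics under $w_\Phi$, with the Liouville measure, form a system of walls. Its distance is $d_\H(w_\Phi(z),w_\Phi(z'))$ and its current is $h_\Phi^*L$.

\begin{lemma}\label{lem:harm}
This system has constants $\big(C(1+\|\Phi\|)^{1/2},\,1\big)$.
\end{lemma}

\begin{proof}
Let $S$ be a side of a wall. The function $z\mapsto d_\H(w_\Phi(z),\H-w_\Phi(S))$ is subharmonic, being a convex function of a harmonic map. It vanishes near each point of $S^1-J(S)$. If $S$ satisfies \eqref{eq:mis}, then Lemma \ref{lem:PL} shows that the image of the wall passes within distance $R=2C_0(1+\|\Phi\|)^{1/2}t$ of $w_\Phi(z)$.

Let $\xi_1,\xi_2$ be the endpoints of a fixed geodesic through $z$. The arc $J(S)$ misses one of them. So the image of the wall crosses one of the two rays from $w_\Phi(z)$ to the points $w_\Phi(\xi_i)$.

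Parametrize the geodesics crossing such a ray by the distance $s$ along the ray and the angle $\theta\in(0,\pi)$. The Liouville measure is then $\frac12\sin\theta\,d\theta\,ds$. If $s>R$, a geodesic passing within $R$ of the origin of the ray has $\sin\theta\leq\sinh R/\sinh s\leq e^{R-s}$. The geodesics in question therefore have measure at most $R+\int_R^\infty e^{2(R-s)}ds=R+\frac12$. The two rays together give $2R+1$.
\end{proof}

\begin{proposition}\label{prop:asym}
If $t_n\to\infty$ and $\|\Phi_n\|/t_n$ is bounded, then
$$
\frac1{2\sqrt{t_n}}\,h_{\Phi_n}^*L-\mu_{\Phi_n/t_n}\to0
$$
in the uniform weak* topology.
\end{proposition}

\begin{proof}
The hypotheses are preserved by recentering, so it suffices to prove weak* convergence. We may assume that $\Phi_n/t_n\to\varphi$ locally uniformly. We may also assume that the uniformly Lipschitz pseudo-metrics
$$
d_n(z,z')=\frac1{2\sqrt{t_n}}\,d_\H(w_{\Phi_n}(z),w_{\Phi_n}(z'))
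$$
converge to a pseudo-metric $d$. By Lemmas \ref{lem:harm}, \ref{lem:four} and \ref{lem:fund}, it is enough to show that $d=d_\varphi$.

Formulas \eqref{eq:metric} and \eqref{eq:lip} give $d_n\geq d_{\Phi_n/t_n}$. Hence $d\geq d_\varphi$ by Lemma \ref{lem:fund}.

For the opposite inequality, integrate the second equation of \eqref{eq:wan} against a smooth cut-off function. Since $0\leq\log e_+\leq\log(1+\|\Phi_n\|)$, the integral of $e_+-e_-$ over a compact set is $O(\log t_n)$. Moreover $(\sqrt{e_+}-\sqrt{e_-})^2\leq e_+-e_-$. Thus $(\sqrt{e_+}-\sqrt{e_-})/\sqrt{t_n}\to0$ in $L^2_{loc}$.

Let $\sigma$ be a smooth compact arc from $z$ to $z'$. Average the $g$-length over small Euclidean translates of $\sigma$, and use \eqref{eq:metric} and the uniform Lipschitz bound at the endpoints. This gives
$$
d(z,z')\leq\int_\sigma|\re\sqrt\varphi|.
$$
If $\varphi=0$ we are done. Otherwise $d(\cdot,p)$ is a $1$-Lipschitz function of $x$ in each coordinate rectangle, and $d\leq d_\varphi$ by Lemma \ref{lem:path}.
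\end{proof}

Theorem 2 follows from Proposition \ref{prop:asym} and the continuity in Theorem 1.

\begin{proof}[Proof of Theorem 3]
For $\|\varphi\|<1$ put $t=1/(1-\|\varphi\|)$ and $\alpha(\varphi)=h_{t\varphi}^*L/(2\sqrt t)$. For $\|\varphi\|=1$ put $\alpha(\varphi)=\mu_\varphi$. The map in the statement is $\varphi\mapsto[\alpha(\varphi)]$.

It is a homeomorphism from the open ball onto $T(X_0)$, by the facts recalled above and in \S 3. It is a bijection from the sphere onto $PML_{bdd}(X_0)$, by Theorem 1 and the relation $\mu_{s\varphi}=\sqrt s\,\mu_\varphi$. The two images are disjoint, since $h^*L$ has full support. Proposition \ref{prop:asym} gives
\begin{equation}\label{eq:close}
\alpha(\varphi_n)-\mu_{\varphi_n}\to0\qquad\text{whenever }\|\varphi_n\|\to1 .
\end{equation}
With Theorem 1, this proves continuity at the points of the sphere.

To prove that the inverse is continuous, suppose that $c_n\alpha(\varphi_n)\to\alpha(\varphi)$ with $c_n>0$. After passing to a subsequence, there are two cases.

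\vskip .2 cm

\noindent {\bf Case 1.} Assume that $\|\varphi_n\|\to1$. By \eqref{eq:close} and Theorem 1, $N(\alpha(\varphi_n))$ is bounded away from $0$, so $c_n$ is bounded. Hence $c_n\mu_{\varphi_n}\to\alpha(\varphi)$. The limit is then a lamination, so $\|\varphi\|=1$. Theorem 1 gives $c_n^2\varphi_n\to\varphi$. Comparing norms, we get $c_n\to1$ and $\varphi_n\to\varphi$.

\vskip .2 cm

\noindent {\bf Case 2.} Assume that $\sup\|\varphi_n\|<1$. By Lemmas \ref{lem:harm} and \ref{lem:bdd}, the corresponding Liouville currents have bounded norms. So $c_n$ is bounded away from $0$. By \eqref{eq:bon}, the mass that these currents give to any fixed box is also bounded away from $0$. Thus $\alpha(\varphi)$ has full support, and $\|\varphi\|<1$. Since the map is a homeomorphism on the open ball, $\varphi_n\to\varphi$.
\end{proof}

\section{Appendix}

We prove the two estimates on subharmonic functions that were used above.

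\begin{lemma}\label{lem:PL}
There is a universal constant $C_0\geq1$ with the following property. Let $J\subset S^1$ be a closed arc with distinct endpoints. Let $v\geq0$ be subharmonic on $\H$ and $A$-Lipschitz for $d_\H$, and suppose that $v$ tends to $0$ at every point of $S^1-J$. Then
$$
v(z)\leq C_0A\,\omega(z,J)\qquad\text{whenever }\omega(z,J)\leq1/2 .
$$
\end{lemma}

\begin{proof}
Assume that $A=1$, and use the upper half-plane with $J=[0,\infty]$. Put $\theta=\pi-\arg z$, so that $\omega(z,J)=\theta/\pi$. We must estimate $v$ in the quadrant $0<\theta<\pi/2$.

The function $v$ extends continuously by $0$ to the negative real axis. In the quadrant, the Lipschitz condition gives
$$
v(z)\leq v(i)+\big|\log|z|\big|+\log(2/\theta).
$$
Apply the maximum principle in the part of the quadrant where $1/r<|z|<r$. At a fixed point, the harmonic measure on the two circular arcs has density $O(r^{-2})$ with respect to $d\theta$. So their contribution tends to $0$ as $r\to\infty$. Hence $v$ is at most the Poisson integral in the quadrant of the values $u(s)=v(ie^s)$, with zero data on the negative axis.

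The point with $|z|=e^s$ and $\theta=\pi/8$ is at distance less than $2$ from $ie^s$. Therefore
$$
u(s)\leq2+\int_\R k(s')\,u(s+s')\,ds',
$$
where $k\geq0$ is a fixed kernel with exponential decay and total mass $1/4$. Since $u(s+s')\leq u(s)+|s'|$, we get $u(s)\leq C+u(s)/4$. Thus $u$ is bounded by a universal constant, and the Poisson bound gives $v\leq C\theta$ in the quadrant.
\end{proof}

\begin{corollary}\label{cor:PL}
Let $v\geq0$ be subharmonic and Lipschitz for $d_\H$. If $v$ tends to $0$ at all points of $S^1$ with at most two exceptions, then $v=0$.
\end{corollary}

\begin{proof}
Choose two distinct points that include the exceptions. Apply Lemma \ref{lem:PL} to each of the two arcs that they bound. This shows that $v$ is bounded. The maximum principle for bounded subharmonic functions allows finitely many exceptional boundary points, so $v=0$.
\end{proof}

\end{document}
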